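# The random-cluster model in the hyperbolic plane: non-uniqueness phase and tree-like clusters

Claude

*Autonomous unpublished manuscript*

## 1 Introduction

### 1.1 Overview of the contents

This paper concerns the random-cluster model, with an arbitrary cluster weight $q\ge1$, on periodic graphs in the hyperbolic plane $\mathbb H^2$. I prove that there is always an interval of parameters with infinitely many infinite clusters. This holds for the free measure on all such graphs, and also for the wired measure on tilings. The reason is that long open cycles are exponentially rarer than long open paths, both at the critical point and slightly above it.

Section 2 collects the tools. Section 3 states the key estimate, whose proof is postponed to Section 7. Sections 4 and 5 use it to bound the 2-edge-connected parts of critical clusters. Section 6 completes the proofs of the main theorems.

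### 1.2 The model and its threshold parameters

Fix $q\ge1$. For $p\in(0,1)$ put $v=p/(1-p)$. The *random-cluster measure* on a finite graph gives a set $\omega$ of *open* edges a probability proportional to $v^{|\omega|}q^{k(\omega)}$. Here $k(\omega)$ counts the connected components, called *clusters*. The case $q=1$ is Bernoulli percolation, and $q=2,3,\dots$ correspond to the Ising and Potts models.

On an infinite graph $G$ one takes limits along an exhaustion by finite subgraphs. Deleting the exterior gives the *free* measure, and contracting it to a vertex gives the *wired* measure. For each of them, $p_c$ is the infimum of those $p$ for which there is a.s. an infinite cluster, and $p_u$ is the infimum of those for which there is a.s. exactly one. On a unimodular quasi-transitive graph there are infinitely many infinite clusters for $p\in(p_c,p_u)$ [HJL, Section 3]. This interval is the *non-uniqueness phase*.

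### 1.3 Earlier results on the non-uniqueness phase

For $q=1$, Benjamini and Schramm [BS96] conjectured that $p_c<p_u$ on every non-amenable quasi-transitive graph. Lalley [La] proved this for a class of Fuchsian groups, Benjamini and Schramm [BS01] for transitive planar graphs with one end, and Hutchcroft [H19] for hyperbolic graphs. The recent preprint [OA] treats bond percolation in full generality.

Much less is known for $q>1$. Häggström, Jonasson and Lyons [HJL] studied the four thresholds, above all on planar non-amenable graphs. Their work leaves open whether
$$p_c^{\rm free}<p_u^{\rm free}\qquad\text{and}\qquad p_c^{\rm wired}<p_u^{\rm wired}\tag{1.1}$$
always hold there. On a given one-ended planar graph, comparison with Bernoulli percolation gives (1.1) only for a bounded range of $q$. Hutchcroft [H23, Corollary 5.2] settled $q=2$ for transitive plane graphs with transitive dual, using the continuity of the Ising transition. To my knowledge, (1.1) was not known for all $q$ on any tiling.

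The duality argument of [BS01] breaks down because duality exchanges the free and wired measures, and these can be far apart. On regular hyperbolic tilings with large $q$ one even has $p_u^{\rm wired}<p_c^{\rm free}$ [HJL]. The free measure has no infinite cluster at $p_c^{\rm free}$, but in general it is only left-continuous in $p$. It might therefore jump straight into the uniqueness phase, as it does on $\mathbb Z^2$ for $q>4$ [DGHMT]. The task is to exclude such a jump.

### 1.4 The graph and the main theorems

By a *periodic tiling* I mean a tiling of $\mathbb H^2$ by compact polygons, invariant under a cocompact discrete group of isometries, in which two tiles share at most one vertex or one side.

**Theorem 1.1.** *On the graph of any periodic tiling of $\mathbb H^2$, both inequalities (1.1) hold for every $q\ge1$.*

Every transitive, non-amenable, planar graph with one end is the graph of such a tiling (see [BS01, Proposition 2.1] and its proof). For the free measure, planarity is not needed.

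**Assumption 1.2.** $\Gamma$ is a discrete, torsion-free, cocompact group of orientation-preserving isometries of $\mathbb H^2$. The graph $G=(V,E)$, with $V\subset\mathbb H^2$, is simple, connected and $\Gamma$-invariant, and has finitely many orbits of vertices and of edges. Every edge lies on a cycle. Edges are allowed to cross.

By Selberg's lemma, this covers periodic tilings, their duals, and Cayley graphs of cocompact Fuchsian groups with arbitrary finite generating sets.

**Theorem 1.3.** *Let $G$ satisfy Assumption 1.2 and let $q\ge1$. Then $p_c^{\rm free}<p_u^{\rm free}$. Moreover, the free probability that a given vertex lies in an infinite cluster is continuous at $p_c^{\rm free}$.*

**Definition 1.4.** A *bridge* of $\omega$ is an open edge lying on no open cycle. The *blocks* of $\omega$ are the components left after all bridges are deleted. I write $K(x)$ and $B(x)$ for the cluster and the block of $x$, and $|B|$ for the number of vertices of $B$.

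Both theorems follow from the next one.

**Theorem 1.5.** *Let $G$ satisfy Assumption 1.2 and let $q\ge1$. There are $\varepsilon,c,C>0$ such that, under the free measure with any $p\le p_c^{\rm free}+\varepsilon$, the probability that $|B(x)|\ge n$ is at most $Ce^{-cn}$, for all $x$ and $n$.*

**Remark 1.6.** Bounding $p_u$ from below through the scarcity of cycles is an idea of Schramm [Ly, Theorem 3.9]. Random barriers were used to obtain superexponential estimates for random walks by Gouëzel and Lalley [GL] and Gouëzel [Go]. They rely on the multiplicativity of path weights, which fails here, as does the BK inequality. Section 7 supplies a substitute.

## 2 Preliminaries

Assumption 1.2 is in force from now on, and $p_c=p_c^{\rm free}$. Comparison with Bernoulli percolation gives $0<p_c<1$.

### 2.1 Geometry of the graph

**Notations 2.1.** The hyperbolic distance is $d$, and $\mathbb B(z,r)$ is an open ball. The set $V_0$ contains one vertex from each $\Gamma$-orbit, and $o\in V_0$. Positive constants $c,C$ may depend on $G$, $q$ and on parameters already fixed, but never on a base point.

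By cocompactness and connectedness, I can fix $\Delta\ge1$ with three properties:

- adjacent vertices are at distance at most $\Delta$;
- every point of $\mathbb H^2$ is within $\Delta$ of a vertex;
- for any curve of length $t$ between two vertices, there is a path of $G$ with the same ends and at most $C(1+t)$ edges, whose vertices are within $\Delta$ of the curve.

Put $D=\Delta+1$. A ball of radius $t$ contains at most $Ce^t$ vertices. A neighbourhood of fixed width of a segment of length $t$ contains at most $C(1+t)$. An edge *crosses* a geodesic if its ends lie on opposite sides. The random geodesics used below a.s. contain no vertex, and I assume this without further mention.

### 2.2 The free measure

For $H\subseteq E$, let $\phi_{H,p}$ be the free measure of $(V,H)$, with the edges outside $H$ regarded as closed. Write $\phi_p=\phi_{E,p}$. The following facts are standard; see [Gr, Chapters 3 and 4] and [HJL, Section 2].

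**(F1)** The measure $\phi_{H,p}$ satisfies the FKG inequality and is stochastically increasing in $H$ and in $p$. Different components of $H$ carry independent configurations.

**(F2)** Given all other edges, $e\in H$ is open with probability $p$ if its ends are joined by an open path avoiding $e$, and with probability $\tilde p=p/(p+q(1-p))$ otherwise. For finite $F$, conditioning $\phi_{H,p}$ on $F$ being closed gives $\phi_{H\setminus F,p}$. Hence, if $f\ge0$ does not depend on the edges of $F$,
$$\phi_{H,p}[f]\le(1-p)^{-|F|}\phi_{H\setminus F,p}[f].\tag{2.1}$$

**(F3)** Let $f$ be bounded and increasing, with $f(\omega)=\sup\{f(\omega'):\omega'\subseteq\omega\text{ finite}\}$. Then $\phi_{H,p}[f]$ is the supremum of $\phi_{H',p}[f]$ over finite $H'\subseteq H$. In particular, it is left-continuous in $p$.

The graph $G$ is non-amenable, unimodular and quasi-transitive. So the number of infinite clusters is a.s. constant and equal to $0$, $1$ or $\infty$, and it is $0$ under $\phi_{p_c}$ [HJL, Section 3 and Theorem 3.1].

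**Lemma 2.2.** *Let $B$ be a finite subgraph with $k(B)$ components. Let $\mathcal D$ be a decreasing event on which no two distinct vertices of $B$ are joined by an open path. Put $\mathcal D^B=\{\omega\cup E(B):\omega\in\mathcal D\}$. If $E(B)\subseteq H'\subseteq H$ and $p\le p'$, then*
$$\phi_{H,p}(\mathcal D^B)\le\phi_{H',p}(\mathcal D^B),\qquad \phi_{H,p'}(\mathcal D^B)\le(v'/v)^{|E(B)|}\phi_{H,p}(\mathcal D^B).$$

*Proof.* Opening the edges of $B$ one at a time and using (F2) gives
$$\phi_{H,p}(\mathcal D^B)=v^{|E(B)|}q^{k(B)-|B|}\phi_{H,p}(\mathcal D).$$
By (F1), the last factor decreases in $H$ and in $p$. ∎

**Remark 2.3.** I apply the lemma to two kinds of events.

1. "$B$ is a block", where $B$ is connected and bridgeless. Here $\mathcal D$ says that no open path joins two vertices of $B$ and no open cycle meets $B$.
2. "$B$ is the union of all clusters with property $\mathcal P$", where $\mathcal P$ is increasing and fails for single vertices. Here $\mathcal D$ says that all edges touching $B$ are closed and no cluster has $\mathcal P$.

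### 2.3 The critical two-point function

**Lemma 2.4.** *If $p<p_c$, then $\phi_p[|K(o)|]<\infty$.*

*Proof.* Hutchcroft [H20] proves this for transitive graphs. Here is the adaptation, with the integration done as in [DRT]. Let $f_n(p)=\phi_p(|K(o)|\ge n)$ and $S_n=f_1+\dots+f_n$. Section 2.2 and Proposition 3.1 of [H20] apply to any graph. They bound the lower right derivative by
$$f_n'\ge\frac12\left(\frac{(1-e^{-1})\,n}{\sup_x\phi_p[\min(|K(x)|,n)]}-1\right)f_n.$$
The supremum may be taken over $V_0$, so by FKG it is at most $CS_n$. Thus $f_n'\ge(cn/S_n-1)f_n$ on $[p,p_c]$.

Take $p<p'<p''<p_c$, and put $T_n=(\log n)^{-1}\sum_{m\le n}f_m/m$. Since $\sum_{m\le n}f_m/S_m\ge\frac12\log S_n$, integration over $[p',p'']$ gives
$$2T_n(p'')\ge\frac c2(p''-p')\frac{\log S_n(p')}{\log n}.$$
The left side tends to $0$, so $S_n(p')=n^{o(1)}$. Integration over $[p,p']$ now gives $f_n(p)\le\exp(1-c(p'-p)n/S_n(p'))$, which is summable. ∎

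Everywhere below, except in Section 6, an omitted parameter $p$ equals $p_c$. Let $\tau(x,y)=\phi(y\in K(x))$.

**Lemma 2.5.** *For all $x$ and $n$, we have $\sum_{y:\,n\le d(x,y)<n+1}\tau(x,y)\le C$.*

*Proof.* I follow [Go, Lemma 2.5]. Write $|\gamma|=d(o,\gamma o)$. For $p\in[p_c/2,p_c)$, let $u_n$ be the sum of $\phi_p(\gamma o\in K(o))$ over $n\le|\gamma|<n+1$.

The group $\Gamma$ fixes no point of $\partial\mathbb H^2$. By compactness, there is a finite $F\subset\Gamma$ such that any $\gamma,\gamma'$ admit $f\in F$ with $|\gamma f\gamma'|\ge|\gamma|+|\gamma'|-C$. Then $\gamma o$ lies within bounded distance of the segment $[o,\gamma f\gamma'o]$. So, for given $n$, each product comes from boundedly many pairs with $|\gamma|,|\gamma'|\in[n,n+1)$.

FKG therefore gives $u_n^2\le C\sup_m u_m$, with $C$ independent of $p$. The supremum is finite by Lemma 2.4, hence at most $C$. Let $p\uparrow p_c$ and use (F3). Vertices outside $\Gamma o$ are handled by FKG once more. ∎

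## 3 Shadows of wide clusters

Fix $z\in\mathbb H^2$ and view $\mathbb H^2$ in the Poincaré disc centred at $z$. Let $|x-y|$ be the Euclidean distance there, and let $\sigma$ be the normalised length on the boundary circle.

**Definition 3.1.** The *shadow* of a vertex $x$ is the set of $\xi\in\partial\mathbb H^2$ for which the ray $[z,\xi)$ passes within $D$ of $x$. A cluster is *$\alpha$-wide* if it has two vertices at Euclidean distance at least $\alpha$. Let $\Xi(\alpha,r)$ be the union of the shadows of those vertices outside $\mathbb B(z,r)$ which belong to $\alpha$-wide clusters.

The shadow of $x$ and all neighbours of $x$ lie within Euclidean distance $Ce^{-d(z,x)}$ of $x$. The set $\Xi(\alpha,r)$ increases with $\omega$. So the next two estimates hold for every $\phi_H$ as well.

**Lemma 3.2.** *For every $\alpha>0$, we have $\phi[\sigma(\Xi(\alpha,r))]\le Ce^{-r/2}$ for all $z$ and $r\ge0$.*

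*Proof.* If $K(x)$ is $\alpha$-wide, it has a vertex at Euclidean distance at least $\alpha/2$ from $x$. Walk from that vertex towards $x$ until the distance drops below $\alpha/4$. The edges used have total Euclidean length at least $\alpha/4$, so
$$\sum_{y\in K(x),\ |x-y|\ge\alpha/4}e^{-d(z,y)}\ge c.$$
Since $d(z,x)+d(z,y)\ge d(x,y)$, the expectation is at most $C\sum e^{-d(x,y)}\tau(x,y)$, summed over pairs with $d(z,x)\ge r$ and $|x-y|\ge\alpha/4$.

For such a pair, the segment $[x,y]$ passes within a bounded distance of $z$. Hence $d(x,y)\ge r-C$, and the $\Gamma$-orbit of the pair contributes at most $C(1+d(x,y))$ terms. By Lemma 2.5, the sum is at most $C\sum_{n\ge r-C}(1+n)e^{-n}$. ∎

The key estimate says that a shadow of fixed size is far less likely than this first moment suggests.

**Theorem 3.3 (superexponential decay).** *For all $\alpha,a,\lambda>0$ there is $C$ such that, for all $z$ and $r\ge0$,*
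$$\phi\big(\sigma(\Xi(\alpha,r))>a\big)\le Ce^{-\lambda r}.$$

Its proof is in Section 7 and uses only the results above. I apply it to find cheap cuts.

**Definition 3.4.** Let $g$ be a geodesic through $z$. It is *$r$-clean* for a subgraph $B$ if all vertices of $B$ within $D$ of $g$ lie in $\mathbb B(z,r)$. Equivalently, neither end of $g$ lies in the shadow of a vertex of $B$ outside that ball. An edge crossing $g$ is *inner* if both its ends are in $\mathbb B(z,r)$, and *outer* otherwise.

For $r\ge1$ there are at most $Cr$ inner edges. If $g$ is $r$-clean for $B$, then $B$ has no outer edge.

## 4 Cycles are rarer than paths

**Proposition 4.1.** *For all vertices $x,y$, with $\ell=d(x,y)$,*
$$\phi(y\in B(x))\le Ce^{-c\ell}\tau(x,y)+Ce^{-2\ell}.$$

We may assume that $\ell$ is large. Let $z_j$ be the point of $[x,y]$ at distance $jL$ from $x$, for $1\le j\le m=\lfloor\ell/L\rfloor-1$. A *transversal* at $z_j$ is a geodesic through $z_j$ making an angle at least $\pi/4$ with $[x,y]$. A random transversal has a uniformly distributed angle.

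The constant $L$ is chosen as follows. In the disc centred at $z_j$, put $[x,y]$ on the real axis. For some $\alpha>0$, the $D$-neighbourhoods of all transversals at $z_j$ stay at Euclidean distance at least $2\alpha$ from $\pm1$. Take $L$ so large that, for every transversal at $z_{j\pm1}$, the $\Delta$-neighbourhood of the half-plane beyond it lies within Euclidean distance $\alpha$ of $\pm1$.

On the event $y\in B(x)$, let $r_j$ be the least integer $r$ such that a random transversal at $z_j$ is $r$-clean for $B(x)$ with probability at least $1/2$. Then $1\le r_j<\infty$.

### 4.1 Most cuts are short

**Lemma 4.2.** *There is $M$ such that $\phi\big(y\in B(x),\ \sum_jr_j\ge Mm\big)\le Ce^{-2\ell}$.*

*Proof.* Fix values $r_1,\dots,r_m$ with sum $N$. Let $\mathcal A$ be the event that $y\in B(x)$ and these values occur. Let $\mathcal I$ be a parity class of indices with $\sum_{j\in\mathcal I}r_j\ge N/2$, and let $\mathcal I'$ be the other class. I cut at the indices in $\mathcal I'$ and gain at those in $\mathcal I$.

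Choose independent random transversals $g_j$ for $j\in\mathcal I'$. Let $O$ be the set of their outer edges, with respect to the radii $r_j$. For $j\in\mathcal I$, the *slab* of $j$ is the component of the complement of these transversals that contains $z_j$. Let $\mathcal E_j$ be the event that the configuration restricted to this slab satisfies $\sigma(\Xi(\alpha,r_j-1))>1/8$, with base point $z_j$.

Whatever the transversals are, $\mathcal A\subseteq\mathcal E_j$. Indeed, more than half of the transversals at $z_j$ fail to be $(r_j-1)$-clean. So the offending vertices of $B(x)$ have shadows of total measure more than $1/8$. Each of these vertices lies in the slab. It is joined inside the slab to a vertex within $\Delta$ of $g_{j-1}$ or $g_{j+1}$. By the choice of $L$, its cluster in the slab is $\alpha$-wide.

Every block compatible with $\mathcal A$ avoids $O$ with probability at least $2^{-m}$. Summing Lemma 2.2 over such blocks gives
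$$\phi(\mathcal A)\le2^m\,\mathbb E\big[\phi_{E\setminus O}(\mathcal A)\big]\le2^m\,\mathbb E\Big[\phi_{E\setminus O}\Big(\bigcap_{j\in\mathcal I}\mathcal E_j\Big)\Big].$$
By (2.1), deleting the inner edges as well costs a factor $e^{C_0N}$, where $C_0$ depends only on $G$ and $q$. The slabs then become independent. So, for any $\lambda$, Theorem 3.3 gives
$$\phi(\mathcal A)\le C_\lambda^m\,e^{C_0N-\lambda N/2}.$$
There are at most $2^N$ vectors $(r_j)$ with sum $N$. Take $\lambda=2C_0+4$ and sum over $N\ge Mm$. The result is at most $2C_\lambda^me^{-Mm}$, which suffices for large $M$. ∎

### 4.2 Inserting bridges

The next step is a local modification in the style of Kesten [Ke] and Aizenman and Grimmett [AG]. Call an open edge *pivotal* if it lies on every open path from $x$ to $y$.

*Proof of Proposition 4.1.* Suppose that $y\in B=B(x)$. Call $j$ *good* if $r_j\le2M$. For a good $j$, fix a $2M$-clean transversal $g_j$, and let $u$ be the signed distance to it. Let $Q_j\subset\mathbb B(z_j,2M)$ be the set of vertices of $B$ with $|u|\le D$.

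**The patch.** Take a constant $R_1>2M+\Delta$ such that $\mathbb B(z_j,R_1)$ contains a path from $\{u>D\}$ to $\{u<-D\}$. By following curves in $\{u>D\}$, find a connected subgraph $J^+\subset\{u>0\}$ containing every vertex of $\mathbb B(z_j,R_1)$ with $u>D$. Define $J^-\subset\{u<0\}$ symmetrically. Both lie in $\mathbb B(z_j,R_2)$ for a constant $R_2\ge R_1$.

Let $J^0$ be a shortest path inside $\mathbb B(z_j,R_1)$ from $J^+$ to $J^-$. Its interior vertices satisfy $|u|\le D$. The graph $J_j=J^+\cup J^0\cup J^-$ is connected. It contains every vertex of $B\setminus Q_j$ that has a neighbour in $Q_j$.

Choose an integer $L'$ so large that, whenever $|i-j|\ge L'$, the ball $\mathbb B(z_i,R_2)$ is at distance more than $D$ from $\mathbb B(z_j,R_2)$ and from all transversals at $z_j$. Let $\mathcal J$ be a residue class modulo $L'$ in $[L',m-L']$.

**The modification.** Let $T\subseteq\mathcal J$ consist of good indices. Put $Q=\bigcup_{j\in T}Q_j$, $J=\bigcup_{j\in T}J_j$ and $B'=(B\setminus Q)\cup J$. Obtain $\omega_T$ from $\omega$ by opening all edges of $B'$ and closing all other edges that touch $Q$ or $J$. Three observations locate the pivotal edges of $\omega_T$.

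1. A path from $x$ to $y$ in $B$ can be rerouted through $J_j$ wherever it visits $Q_j$. Since $B$ is bridgeless, the original path can be chosen to avoid any given edge. So $x$ and $y$ are joined in $\omega_T$, and no edge outside $J$ is pivotal.
2. Every simple open path from $x$ to $y$ in $\omega_T$ lies in $B'$. Otherwise, a piece of it would be a path of $\omega\setminus E(B)$ between distinct vertices of $B$. This is impossible because $B$ is a block.
3. For $j\in T$, each edge of the corresponding $J^0$ separates $x$ from $y$ in $B'$. By observation 2, it is pivotal.

Thus $\omega_T$ belongs to the following event $\mathcal A_T'$: the vertices $x,y$ are joined, and $T$ is exactly the set of $j\in\mathcal J$ for which $\mathbb B(z_j,R_2)$ contains a pivotal edge.

**Counting.** The changes are confined to a deterministic set of at most $C|T|$ edges. By (F2), for some constant $\kappa>0$,
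$$\kappa^{|T|}\,\phi(y\in B(x),\text{ all }j\in T\text{ are good})\le\phi(\mathcal A'_T).$$
The events $\mathcal A'_T$ are disjoint, so summing over $T\subseteq\mathcal J$ gives
$$\phi\big[(1+\kappa)^{\#\{\text{good }j\in\mathcal J\}};\ y\in B(x)\big]\le\tau(x,y).$$
If $\sum r_j<Mm$, at least $m/2$ indices are good. Some class $\mathcal J$ then contains at least $m/(3L')$ of them. This case has probability at most $L'(1+\kappa)^{-m/(3L')}\tau(x,y)$, and Lemma 4.2 covers the other case. ∎

Put $b(n)=\max_x\phi(|B(x)|\ge n)$.

**Corollary 4.3.** *There is $\beta>0$ such that $b(n)\le Cn^{-1-\beta}$.*

*Proof.* If $|B(x)|\ge n$, then at least $n/2$ vertices of $B(x)$ are at distance at least $\log n-C$ from $x$. By Proposition 4.1 and Lemma 2.5, the expected number of such vertices is at most $Cn^{-\beta}$. ∎

## 5 Exponential decay of the block size at $p_c$

The exponent in Corollary 4.3 exceeds $1$. This is enough for the bound to improve itself when a large block is cut in two.

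**Lemma 5.1.** *Let $g$ be a geodesic through $z$, let $r\ge1$, and let $n_1,n_2>0$. Consider the blocks for which $g$ is $r$-clean and which have at least $n_1$ vertices on its left and at least $n_2$ on its right. Their expected number is at most $e^{Cr}b(n_1)b(n_2)$.*

*Proof.* Every edge of $G$ lies on a cycle of bounded length. So there is a connected bridgeless subgraph $J$, with at most $Cr$ edges, containing all inner edges. Let $\omega_1,\omega_2$ be the restrictions of $\omega$ to the two sides of $g$. Let $\mathcal E_i$ be the increasing event that the block of $\omega_i\cup J$ containing $J$ has at least $n_i$ vertices.

Suppose that $B$ is one of the blocks counted. It crosses $g$ only by inner edges. So a cycle of $B$ either stays on one side, or meets that side in paths with both ends in $J$. Hence the part of $B$ on either side, together with $J$, is connected and bridgeless. Both $\mathcal E_i$ therefore occur.

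Each block counted contains an inner edge, so there are at most $Cr$ of them. By Lemma 2.2, their expected number is at most $Cr\,\phi_{E\setminus O}(\mathcal E_1\cap\mathcal E_2)$, where $O$ is the set of outer edges. By (2.1) and (F1), this is at most $e^{Cr}\phi(\mathcal E_1)\phi(\mathcal E_2)$. Finally, FKG gives $b(n_i)\ge\tilde p^{|E(J)|}\phi(\mathcal E_i)$. ∎

Fix a point $z_0\notin V$.

**Lemma 5.2.** *There are $c_0,n_0>0$ such that every set of $n\ge n_0$ vertices has a* centre *$z\in\Gamma z_0$ in the following sense: with probability at least $c_0$, a uniform geodesic through $z$ leaves at least $c_0n$ of the vertices on each side.*

*Proof.* Let $z\in\Gamma z_0$ minimise the sum of the distances to the given vertices. Let $\rho$ be such that every point is within $\rho$ of $\Gamma z_0$.

Consider a cone at $z$ with half-angle $\vartheta=\rho/\sinh(10\rho)$. Move by $10\rho$ along its axis, and then to a nearest point of $\Gamma z_0$. The distance to each vertex of the cone outside $\mathbb B(z,10\rho)$ drops by at least $8\rho$. Every other distance grows by at most $11\rho$. By minimality, the cone contains at most $11n/19+C\le2n/3$ of the vertices.

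So at least $n^2/3$ ordered pairs subtend an angle at least $\vartheta$ at $z$. Each is separated by the geodesic with probability at least $\vartheta/\pi$. If $n_1,n_2$ are the numbers of vertices on the two sides, then $\mathbb E[2n_1n_2]\ge\vartheta n^2/(3\pi)$. Hence $\mathbb E\min(n_1,n_2)\ge\vartheta n/(6\pi)$, and $c_0=\vartheta/(12\pi)$ works. ∎

**Proposition 5.3.** *We have $b(n)\le Ce^{-cn}$.*

*Proof.* The group $\Gamma$ acts freely on finite non-empty subgraphs. In each orbit of subgraphs with at least $n_0$ vertices, choose a representative with centre $z_0$. For any set $I$ of integers not smaller than $n_0$,
$$\sum_{x\in V_0}\phi(|B(x)|\in I)=\sum_{\text{representatives }B,\ |B|\in I}|B|\,\phi(B\text{ is a block}).\tag{5.1}$$

Take $z_0$ as the base point. Call $B$ *$r$-fat* if the shadows of its vertices outside $\mathbb B(z_0,r)$ cover measure more than $c_0/4$. Suppose a representative is not $r$-fat. Then, with probability at least $c_0/2$, a uniform geodesic through $z_0$ is $r$-clean for it and leaves at least $c_0|B|$ vertices on each side. The contribution of such representatives to (5.1) can therefore be bounded by averaging Lemma 5.1 over the geodesic.

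An $r$-fat block with fewer than $2n$ vertices has a vertex whose distance from $z_0$ is between $r$ and $\log n+C$. So a configuration has at most $Cn$ such blocks, and none if $r>\log n+C$. For large $r$, an $r$-fat block lies in an $\alpha$-wide cluster, where $\alpha$ depends only on $c_0$. Theorem 3.3 thus applies. For large $r$, any $\lambda$ and $n\ge n_0$, we obtain
$$\phi(n\le|B(x)|<2n)\le C_\lambda n^2e^{-\lambda r}+Cn\,e^{C_1r}b(c_0n)^2.\tag{5.2}$$
Taking $I=\{n\}$ and $r=\log n+C$ instead gives
$$\phi(|B(x)|=n)\le n^{C_2}\max\{b(n_1)b(n_2):n_1+n_2=n,\ n_1,n_2\ge c_0n\}.\tag{5.3}$$

**All polynomial orders.** Suppose that $b(n)=O(n^{-1-\beta})$. Use (5.2) with $r=\frac{\beta}{2C_1}\log n$ and $\lambda$ large, and sum over dyadic scales. This gives $b(n)=O(n^{-1-3\beta/2})$. Starting from Corollary 4.3, we find that $b$ decays faster than every power.

**The exponential bound.** Let $\nu=C_2+2$. For an integer $N$ and $t\ge0$, put
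$$\Phi(t)=\sup_{n\ge1}n^\nu e^{t\min(n,N)}b(n).$$
This function is finite and continuous, and $\Phi(0)$ does not depend on $N$. Sum (5.3) over all sizes at least $n$, using the subadditivity of $\min(\cdot,N)$. For $n\ge n_0$ this gives
$$n^\nu e^{t\min(n,N)}b(n)\le C_3\Phi(t)^2/n.$$
Put $n_*=\max(n_0,6C_3\Phi(0))$ and $t_*=(\log2)/n_*$. Treating $n<n_*$ and $n\ge n_*$ separately, we get
$$\Phi(t)\le\max\Big(2\Phi(0),\ \frac{\Phi(t)^2}{6\Phi(0)}\Big)\qquad\text{for }t\le t_*.$$
So on $[0,t_*]$ the function $\Phi$ takes no value in $(2\Phi(0),6\Phi(0))$. By continuity, $\Phi(t_*)\le2\Phi(0)$. Now let $N\to\infty$. ∎

## 6 Passing the critical point: proofs of the main theorems

*Proof of Theorem 1.5.* Let $v_c=p_c/(1-p_c)$, and let $\deg$ be the maximal degree of $G$. For finite $H$ and $p>p_c$, Lemma 2.2 and (F1) give
$$\phi_{H,p}(|B(x)|=n)\le(v/v_c)^{n\deg}\,\phi_{H,p_c}(|B(x)|=n)\le(v/v_c)^{n\deg}\,b(n).$$
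By Proposition 5.3, the right side decays exponentially for $p=p_c+\varepsilon$ with $\varepsilon$ small. The bound is uniform in $H$.

If $|B(x)|\ge n$, then a finite union of open cycles already witnesses this. So (F3) transfers the tail bound to $\phi_p$. Smaller values of $p$ follow by monotonicity. ∎

*Proof of Theorem 1.3.* Fix $p_c<p'<p\le p_c+\varepsilon$. Sample $\omega$ from $\phi_p$, and delete each open edge independently with a small probability $\delta$.

In finite volume, consider the conditional probability that an edge is open in the thinned configuration, given the other thinned edges. By (F2) it is at least $(1-\delta)\tilde p$. It is at least $(1-\delta)p$ if the ends of the edge are already joined. For small $\delta$, Holley's criterion and a passage to the limit show that the thinned configuration dominates $\phi_{p'}$. In particular, it has an infinite cluster.

By Theorem 1.5, all blocks of $\omega$ are finite. Contracting them turns each cluster into a locally finite tree. Suppose that a.s. all these trees have at most one end. Then each vertex of an infinite cluster is separated from infinity by each of infinitely many bridges. Thinning would destroy all infinite clusters, a contradiction.

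So, with positive probability, some bridge separates two infinite parts of a cluster. Closing it and using (F2), we get at least two infinite clusters with positive probability. Hence there are a.s. infinitely many, and $p_u^{\rm free}\ge p_c+\varepsilon$.

For continuity, fix an edge $e$. Let $\gamma(p)$ be the probability that its ends are joined by an open path avoiding $e$. By (F2), $e$ lies on an open cycle with probability $p\gamma(p)$, and is open with probability $p\gamma(p)+\tilde p(1-\gamma(p))$. For $p$ slightly above $p_c$, blocks are finite, so Lemma 2.2 gives
$$p_c\gamma(p_c)\le p\gamma(p)\le\sum_{B\ni e}(v/v_c)^{|E(B)|}\phi_{p_c}(B\text{ is a block}).$$
By dominated convergence, the right side tends to $p_c\gamma(p_c)$ as $p\downarrow p_c$. Thus the edge marginals converge. Since $\phi_p$ dominates $\phi_{p_c}$, it converges weakly to $\phi_{p_c}$. Consequently
$$\limsup_{p\downarrow p_c}\phi_p(|K(x)|=\infty)\le\inf_n\phi_{p_c}(|K(x)|\ge n)=0.\qquad∎$$

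*Proof of Theorem 1.1.* The graph $G$ of the tiling and its dual $G^\dagger$ both satisfy Assumption 1.2. Theorem 1.3 for $G$ gives the first inequality.

Define the decreasing involution $p\mapsto p^*$ by $vv^*=q$. Planar duality [HJL, Proposition 3.5 and its corollary] gives
$$p_c^{\rm wired}(G)=\big(p_u^{\rm free}(G^\dagger)\big)^*,\qquad p_u^{\rm wired}(G)=\big(p_c^{\rm free}(G^\dagger)\big)^*.$$
So Theorem 1.3 for $G^\dagger$ gives the second inequality. ∎

## 7 Proof of the superexponential decay

**Theorem (recalled Theorem 3.3).** *For all $\alpha,a,\lambda>0$ there is $C$ such that $\phi(\sigma(\Xi(\alpha,r))>a)\le Ce^{-\lambda r}$ for all $z$ and $r\ge0$.*

I cut the graph along the sides of a random ideal $k$-gon. After the cut, the $k$ outer half-planes are independent, and Lemma 3.2 can be used in each of them. The difficulty is to show that wide clusters use few of the edges being cut, with an error whose exponential rate grows linearly in $k$.

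### 7.1 Comparison by wiring

For a finite vertex set $A$, let $N(A)$ be the number of clusters meeting $A$. Put
$$\Psi(H,A)=\phi_H[q^{-N(A)}].$$
The function $q^{-N(A)}$ is increasing and satisfies the hypothesis of (F3). So $\Psi$ increases with $H$. Since $N$ is subadditive, FKG gives
$$\Psi(H,A)\ge\prod_j\Psi(H,A_j)\qquad\text{whenever }A\subseteq\bigcup_jA_j.\tag{7.1}$$

**Lemma 7.1.** *Let $S\subseteq T\subseteq U\subseteq H$, where all edges of $T$ have both ends in $A$. If $f\ge0$ depends only on the edges of $T$, then*
$$\phi_H[f]\le\frac{\Psi(H\setminus S,A)}{\Psi(U\setminus S,A)}\,\phi_U[f].$$

*Proof.* By (F3) we may assume that $H$ is finite. Let $\mathcal C$ be the event that all edges of $H\setminus U$ are closed. Let $\phi_H^A$ be the measure in which $A$ is contracted to one vertex.

For any configuration $\zeta$ on $T$, comparison of boundary conditions gives $\phi_H(\mathcal C\mid\zeta)\ge\phi^A_H(\mathcal C)$. Since $\phi_U=\phi_H(\cdot\mid\mathcal C)$,
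$$\frac{\phi_H(\zeta)}{\phi_U(\zeta)}=\frac{\phi_H(\mathcal C)}{\phi_H(\mathcal C\mid\zeta)}\le\frac{\phi_H(\mathcal C)}{\phi_H^A(\mathcal C)}\le\frac{\phi_{H\setminus S}(\mathcal C)}{\phi^A_{H\setminus S}(\mathcal C)}.$$
In the last step the numerator grows, by (F1). The denominator is unchanged, because the edges of $S$ become loops when $A$ is contracted.

The density of $\phi^A_{H\setminus S}$ with respect to $\phi_{H\setminus S}$ is $q^{-N(A)}/\Psi(H\setminus S,A)$. So the last fraction equals the one in the statement. ∎

### 7.2 Two estimates along a typical geodesic

A unit tangent vector $w$ determines a parametrised geodesic. For a point $x$, let $t(x)$ be the parameter of its orthogonal projection. Let $u(x)$ be its signed distance from the geodesic, positive on the left. For a $\Gamma$-invariant function of $w$, the symbol $\int dw$ denotes its Liouville average over the unit tangent bundle of $\Gamma\backslash\mathbb H^2$. This average is invariant under the geodesic flow.

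**Notations 7.2.** Given $R>0$, $W\ge R+2\Delta$ and $s\ge1$, let

- $H_w$ be the set of edges with both ends in $\{u>0\}$;
- $A_w$ be the set of vertices with $|t|\le2s$ and $0<u\le R+2\Delta$;
- $U_w$ be the set of edges with both ends in $\{|t|\le2s+W,\ 0<u\le W\}$;
- $X_w$ be the number of vertices with $|t|\le2s$ and $|u|\le D$ whose clusters have hyperbolic diameter at least $R$.

For a constant $\theta_1>0$ fixed in Lemma 7.4, define two non-negative functions:
$$M_w=\log\frac{\Psi(H_w,A_w)}{\Psi(U_w,A_w)},\qquad L_w=\log\phi[e^{\theta_1X_w}].$$

**Lemma 7.3.** *For all $R,\eta>0$ there is $W$ such that $\int M_w\,dw\le\eta s$ for all large $s$.*

*Proof.* For an interval $I$, let $A(I)$ be the set of vertices with $t\in I$ and $0<u\le R+2\Delta$. Put
$$\varrho=\sup_{\ell>0}\frac1\ell\int\log\Psi\big(H_w,A([0,\ell])\big)\,dw\in(-\infty,0].$$
By flow invariance, $\int\log\Psi(H_w,A_w)\,dw\le4s\varrho$.

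Choose $\ell$ at which the supremum is attained up to $\eta/10$. By (F3) and monotone convergence, there is $W_0\ge R+2\Delta$ such that
$$\int\log\Psi\big(H_w',A([0,\ell])\big)\,dw\ge\ell(\varrho-\eta/5),$$
where $H'_w$ is the part of $H_w$ inside $\{-W_0\le t\le\ell+W_0,\ u\le W_0\}$.

Take $W=W_0+\ell$, and cover $[-2s,2s]$ by $\lceil4s/\ell\rceil$ consecutive intervals of length $\ell$. The corresponding shifts of $H'_w$ all lie in $U_w$. By (7.1), monotonicity and flow invariance,
$$\int\log\Psi(U_w,A_w)\,dw\ge(4s+\ell)(\varrho-\eta/5).$$
Subtracting gives $\int M_w\,dw\le4\eta s/5+C$. ∎

**Lemma 7.4.** *There is $\theta_1>0$, depending only on $G$, with the following property. For every $\eta>0$ there is $R$ such that $\int L_w\,dw\le\eta s$ for all $s$.*

*Proof.* Let $Y$ be the set of all vertices with $|u|\le D$. At most $C_4(1+\ell)$ of them lie within distance $\ell$ of a given one. Put $\theta_1=1/(2C_4)$. For a finite cluster $K$, let $f(K)=e^{\theta_1|K\cap Y|}$ if $K$ has diameter at least $R$, and let $f(K)=1$ otherwise.

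For every $H$ and every finite $Y'\subset Y$,
$$\phi_H\Big[\prod_{K\text{ meets }Y'}f(K)\Big]\le\prod_{x\in Y'}\phi[f(K(x))].$$
This follows by induction on $|Y'|$. Given the cluster of one vertex, the rest of the configuration has the free law on a smaller graph, and $f\ge1$ is increasing.

Take $Y'=Y\cap\{|t|\le2s\}$. Then $L_w\le\sum_{x\in Y'}\phi[f(K(x))-1]$. Flow invariance and unfolding to $\mathbb H^2$ give
$$\int L_w\,dw\le Cs\sum_{x\in V_0}\int_{\Omega_x}\phi[f(K(x))-1]\,d\mu(w).\tag{7.2}$$
Here $\mu$ is the Liouville measure on the unit tangent bundle of $\mathbb H^2$, and $\Omega_x=\{w:x\in Y,\ 0\le t(x)<1\}$.

All clusters are finite, so $f(K(x))-1\to0$ a.s. as $R\to\infty$. Moreover,
$$f(K(x))\le\sum_{y\in K(x)\cap Y}e^{(1+d(x,y))/2}.$$
The set of $w\in\Omega_x$ for which $y\in Y$ has measure at most $Ce^{-d(x,y)}$. So this majorant has integral at most $C\sum_y\tau(x,y)e^{-d(x,y)/2}$, which is finite by Lemma 2.5. Dominated convergence in (7.2) finishes the proof. ∎

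### 7.3 The random ideal polygon

Fix $\alpha>0$, $a\in(0,1)$, $k\ge4$ and the base point $z$. Let $I_1,\dots,I_k$ be arcs of measure $a/(8k)$, centred at $k$ equally spaced points of the circle. Choose $\xi_i\in I_i$ uniformly and independently.

Let $P$ be the ideal polygon with these vertices. Let $g_i$ be its side joining $\xi_i$ and $\xi_{i+1}$, and let $\Pi_i$ be the open half-plane beyond $g_i$. Let $E^\circ$ be the set of edges crossing no side. Given $s\ge1$, split the remaining edges into the set $S$ of those with both ends in $\mathbb B(z,s)$ and the set $O$ of all others. Then $|S|\le C_5ks$, where $C_5\ge1$ depends only on $G$.

Let $X$ be the number of open edges of $S$ that lie in $\alpha$-wide clusters. Put $\theta=\theta_1/\deg$. It is essential that $\theta$ does not depend on $k$.

**Proposition 7.5.** *If $s$ is large enough in terms of $\alpha,a,k$, then with probability at least $3/4$ the polygon satisfies*
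$$\phi_{E\setminus O}[e^{\theta X}]\le e^s.\tag{7.3}$$

*Proof.* Let $w_i$ be the unit vector tangent to $g_i$, with $\Pi_i$ on its left, at a uniform point within distance $1$ of the projection of $z$. In terms of the two ends of a geodesic and the time along it, the Liouville measure is proportional to $|\xi-\xi'|^{-2}d\xi\,d\xi'\,dt$. So the law of $w_i$ has a bounded density, supported over a bounded ball around $z$. Hence, for every $\Gamma$-invariant $F\ge0$,
$$\mathbb E F(w_i)\le C_6\int F\,dw,\qquad C_6=C_6(a,k).$$
Put $\eta=1/(16kC_6)$. Choose $R$ by Lemma 7.4, and then $W$ by Lemma 7.3.

**The sets to be compared.** Let $A$ consist of all the $A_{w_i}$ and of the vertices in $P\cap\mathbb B(z,2s)$. Let $U$ consist of all the $U_{w_i}$, of the edges with both ends in $P$, and of $S$. Let $T$ be the set of edges of $E\setminus O$ with both ends in $A$. For large $s$, the set $A$ contains every vertex within $R+\Delta$ of an end of an edge of $S$. Thus $S\subseteq T\subseteq U\subseteq E\setminus O$.

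Both $E^\circ$ and $U\setminus S$ split into their parts in $P,\Pi_1,\dots,\Pi_k$, and they agree in $P$. The quantity $\Psi$ factorises over these parts, so
$$\frac{\Psi(E^\circ,A)}{\Psi(U\setminus S,A)}=\exp\sum_iM_{w_i}.\tag{7.4}$$

**Separating the cusps.** There is $r_0=r_0(a,k,W)$ with two properties. First, outside $\mathbb B(z,r_0)$, the $W$-neighbourhood of $P$ consists of $k$ pieces at mutual distance more than $\Delta$, one at each $\xi_i$. Second, every point of the $i$-th piece within $\Delta$ of $P$ is within $D$ of $g_i$.

Obtain $T'$ and $U'$ from $T$ and $U$ by removing the boundedly many edges with an end in $\mathbb B(z,r_0)$. Then $U'$ splits into vertex-disjoint parts $U'_1,\dots,U'_k$.

Let $X'$ count the edges of $S$ having an end whose cluster in $\omega\cap T'$ has diameter at least $R$. Consider an edge counted by $X$. Apart from boundedly many such edges near $z$, an end of it starts an open path reaching distance $R$. Stopped on first reaching that distance, the path lies in $T'$. Hence, for $\omega\subseteq E\setminus O$,
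$$X\le X'+C,\qquad X'\le\deg\cdot\sum_iX_{w_i}(\omega\cap U'_i).$$

Apply Lemma 7.1 with (7.4), then (2.1), and then (F1). This gives
$$\phi_{E\setminus O}[e^{\theta X}]\le Ce^{\sum_iM_{w_i}}\,\phi_{U'}[e^{\theta X'}]\le C\exp\sum_i(M_{w_i}+L_{w_i}),$$
with $C$ independent of $s$. The logarithm of the left side is non-negative. Its expectation is at most $C+2kC_6\eta s=C+s/8$, which is at most $s/4$ for large $s$. Markov's inequality gives (7.3). ∎

### 7.4 Cutting along the polygon

*Proof of Theorem 3.3.* We may assume that $a<1$, $\lambda\ge1$, and that $r$ is large. Put $s=2\lambda r$. For $\delta\in(0,1)$, the standard bound on binomial sums gives
$$\sum_{F\subseteq S,\ |F|<\delta ks}(1-p)^{-|F|}\le e^{h(\delta)ks},\qquad h(\delta)=\delta\log\frac{eC_5}{\delta(1-p)}.\tag{7.5}$$
First choose $\delta$ with $2\lambda h(\delta)\le a/8$. Then choose $k$ with $ak\ge8\lambda$ and $\theta\delta k\ge2$.

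**Step 1: the estimate after the cut.** Double each $I_i$ about its centre. Let $I_i'$ be the arc between the doubles of $I_i$ and $I_{i+1}$. The doubled arcs have total measure $a/4$. So if $\sigma(\Xi(\alpha,r))>a$, then at least $ak/2$ of the arcs $I'_i$ meet $\Xi(\alpha,r)$ in measure at least $a/(4k)$.

For some $\alpha'=\alpha'(\alpha,a,k)\in(0,\alpha]$ and all large $r$, the following holds. A vertex outside $\mathbb B(z,r)$ whose shadow meets $I'_i$ lies in $\Pi_i$, at Euclidean distance at least $\alpha'$ from the $\Delta$-neighbourhood of $g_i$. If its cluster is $\alpha$-wide, then its cluster inside $\Pi_i$ is therefore $\alpha'$-wide.

Let $\mathcal E$ be the event that, for at least $ak/2$ indices $i$, the configuration restricted to $\Pi_i$ satisfies $\sigma(\Xi(\alpha',r))\ge a/(4k)$. This event is increasing, depends only on $E^\circ$, and contains $\{\sigma(\Xi(\alpha,r))>a\}$. Under $\phi_{E^\circ}$ the half-planes are independent. By Lemma 3.2 and Markov's inequality,
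$$\phi_{E^\circ}(\mathcal E)\le Ce^{-akr/4}.\tag{7.6}$$

**Step 2: removing $O$.** By (F3), it suffices to bound the probability under $\phi_H$, uniformly over finite $H$. By Lemma 3.2, the event $\sigma(\Xi(\alpha,s))>a/(16k)$ has probability at most $Ce^{-s/2}=Ce^{-\lambda r}$. It remains to treat
$$\mathcal A=\{\sigma(\Xi(\alpha,r))>a,\ \ \sigma(\Xi(\alpha,s))\le a/(16k)\}.$$

For a fixed $\omega\in\mathcal A$, with probability at least $1/2$ no $\xi_i$ lies in $\Xi(\alpha,s)$. In that case the $\alpha$-wide clusters use no edge of $O$. Indeed, for large $s$, such an edge has an end outside $\mathbb B(z,s)$ and within $D$ of one of the rays $[z,\xi_i)$.

By Proposition 7.5 and Fubini's theorem, there is a polygon that satisfies (7.3) and
$$\tfrac14\phi_H(\mathcal A)\le\phi_H\big(\sigma(\Xi(\alpha,r))>a,\text{ the $\alpha$-wide clusters avoid }O\big).$$
Fix this polygon. Sum Lemma 2.2 over the possible unions of the $\alpha$-wide clusters, as in Remark 2.3. This bounds the right side by $\phi_{H\setminus O}(\sigma(\Xi(\alpha,r))>a)$.

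**Step 3: removing $S$.** The variable $X$ is increasing, so (7.3) gives
$$\phi_{H\setminus O}(X\ge\delta ks)\le e^{s-\theta\delta ks}\le e^{-s}.$$

Otherwise, the edges of $S$ used by $\alpha$-wide clusters form a set $F$ with $|F|<\delta ks$. For a given $F$, Lemma 2.2 allows us to delete $S\setminus F$. By (F1) and (2.1), the contribution of $F$ is then at most
$$\phi_{E^\circ\cup F}(\mathcal E)\le(1-p)^{-|F|}\phi_{E^\circ}(\mathcal E).$$
By (7.5) and (7.6), these contributions add up to at most
$$Ce^{akr/8-akr/4}\le Ce^{-\lambda r}.$$
This proves Theorem 3.3, and with it Theorems 1.1, 1.3 and 1.5. ∎

**Remark 7.6.** Dimension two enters decisively in Lemma 7.3. The wall of a half-plane is a line, so the effects of its ends are negligible compared with its length. A hyperplane in a higher-dimensional hyperbolic space is non-amenable, and the argument does not apply there. The proof also gives no explicit value of $\varepsilon$ in Theorem 1.5.

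## References

[AG] M. Aizenman, G. Grimmett, *Strict monotonicity for critical points in percolation and ferromagnetic models*, J. Stat. Phys. 63 (1991).

[BS96] I. Benjamini, O. Schramm, *Percolation beyond $\mathbb Z^d$, many questions and a few answers*, Electron. Commun. Probab. 1 (1996).

[BS01] I. Benjamini, O. Schramm, *Percolation in the hyperbolic plane*, J. Amer. Math. Soc. 14 (2001).

[DGHMT] H. Duminil-Copin, M. Gagnebin, M. Harel, I. Manolescu, V. Tassion, *Discontinuity of the phase transition for the planar random-cluster and Potts models with $q>4$*, Ann. Sci. Éc. Norm. Supér. 54 (2021).

[DRT] H. Duminil-Copin, A. Raoufi, V. Tassion, *Sharp phase transition for the random-cluster and Potts models via decision trees*, Ann. of Math. 189 (2019).

[Go] S. Gouëzel, *Local limit theorem for symmetric random walks in Gromov-hyperbolic groups*, J. Amer. Math. Soc. 27 (2014).

[GL] S. Gouëzel, S. Lalley, *Random walks on co-compact Fuchsian groups*, Ann. Sci. Éc. Norm. Supér. 46 (2013).

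[Gr] G. Grimmett, *The Random-Cluster Model*, Springer, 2006.

[HJL] O. Häggström, J. Jonasson, R. Lyons, *Explicit isoperimetric constants and phase transitions in the random-cluster model*, Ann. Probab. 30 (2002), 443–473.

[H19] T. Hutchcroft, *Percolation on hyperbolic graphs*, Geom. Funct. Anal. 29 (2019).

[H20] T. Hutchcroft, *New critical exponent inequalities for percolation and the random cluster model*, Probab. Math. Phys. 1 (2020); arXiv:1901.10363.

[H23] T. Hutchcroft, *Continuity of the Ising phase transition on nonamenable groups*, Comm. Math. Phys. 404 (2023); arXiv:2007.15625.

[Ke] H. Kesten, *On the number of self-avoiding walks*, J. Math. Phys. 4 (1963).

[La] S. Lalley, *Percolation on Fuchsian groups*, Ann. Inst. H. Poincaré Probab. Statist. 34 (1998).

[Ly] R. Lyons, *Phase transitions on nonamenable graphs*, J. Math. Phys. 41 (2000), 1099–1126.

[OA] OpenAI, *Nonuniqueness of percolation on nonamenable quasi-transitive graphs*, preprint, September 2026.
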